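\documentclass[10pt,a4paper,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\e}{\epsilon}
\newcommand{\p}{\partial}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\Uin}{U_{\rm in}}
\newcommand{\Uapp}{U_{\rm app}}

\title{Inelasticity of the head-on collision of solitary water waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the head-on collision of two small solitary gravity waves for the full two-dimensional Euler equations, in finite depth and without surface tension. Up to translations, exactly one solution behaves as two given waves of this kind as $t\to-\infty$. We follow it through the collision and show that waves of height $\e$ emerge with an explicit, nonzero deformation of height $\e^3$. We deduce that the collision is never elastic: no solution which remains small in a Sobolev space is asymptotic to two solitary waves in both directions of time. No rate of convergence is assumed. The proof combines a decomposition of the flow into counterpropagating waves and coupling correctors with a rigidity result, which replaces the nonlinear stability of the solitary waves.
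\end{abstract}

\section{Introduction}
\subsection{Motivation}
Two solitons of the Korteweg-de Vries (KdV) equation leave a collision with their original shapes. This paper asks whether the same is true of the waves that this equation is meant to describe, namely solitary gravity waves on an ideal irrotational fluid of finite depth. We consider head-on collisions. By symmetry, these include the reflection of one wave by a vertical wall.

It has long been expected that such a collision is almost, but not exactly, elastic. The formal expansion of Su and Mirie~\cite{SM} finds a deformation of the outgoing waves at third order in the amplitude, and Byatt-Smith~\cite{By} formally derived a loss of amplitude. A small residual is seen in experiments and computations; see~\cite{CGHHS} and the survey~\cite{CW}. To our knowledge, inelasticity has not been proved. The rigorous long wave results give two decoupled KdV waves~\cite{SW,BCL}, their first correction~\cite{Wr}, and a normal form made of two decoupled equations of the KdV hierarchy~\cite{Ba}. At these orders the collision is elastic. With surface tension, solutions asymptotic to two solitary waves in \emph{one} direction of time were constructed in~\cite{MRT}.

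Inelasticity is known for some scalar models, following the work of Martel and Merle on the quartic KdV equation~\cite{MM11}; see~\cite{MMM} for the BBM equation. For head-on collisions in lattices, an upper bound on the defect is given in~\cite{HW}. These results use the nonlinear stability of the solitary waves to pass from the end of the collision to $t=+\infty$. For gravity waves the literature offers linear stability~\cite{PS}. The energy-momentum functional has infinitely many directions of each sign, the equations are quasilinear, and there is no global Cauchy theory.

Our starting point is the method used by Duch\^ene~\cite{Du} for internal waves, which builds on~\cite{La03,BCL}. The flow is split into two counterpropagating waves and a corrector. The corrector solves transport equations forced by the coupling terms, and it stays bounded in time when the waves are localized. In~\cite{Du} it measures the error of a decoupled model. Here we take exact solitary waves as the decoupled components, compute the corrector one order further, and read the defect from its limit after the crossing. Moreover, the coupling of localized waves dies out on the time scale of the crossing, which is much shorter than the time scale of any instability. This allows us to solve the equations from $t=\pm\infty$. It remains to show that a solution which converges to two solitary waves, at no prescribed rate, is the one obtained in this way.

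\subsection{Main results and outline of the paper}
Gravity and the depth at rest are set to $1$. The fluid occupies $\Omega=\{-1<y<\eta(t,x)\}$, and the velocity potential $\Phi$ is harmonic in $\Omega$, with $\Phi_y=0$ at the bottom. The unknown is $U=(\eta,v)$, where $v=\p_x(\Phi|_{y=\eta})$. We denote by $(V,B)$ the trace of $\nabla\Phi$ at the surface, and set
\[ K(\eta)v=\int_{-1}^{\eta}\Phi_x\,dy,\qquad G(\eta)=-\p_xK(\eta)\p_x .\]
Thus $G(\eta)$ is the Dirichlet-Neumann operator, and $(1+\eta_x^2)B=\eta_xv-\p_xK(\eta)v$. The water waves system reads (see~\cite{La13})
\begin{equation}\label{WW}
\p_tU+\p_xF(U)=0,\qquad F(U)=\Big(K(\eta)v,\ \eta+\tfrac12v^2-\tfrac12(1+\eta_x^2)B^2\Big).
\end{equation}
It conserves the energy $H=\frac12\int(\eta^2+vK(\eta)v)$, whose gradient is $(F_2,F_1)$, and the momentum $P=\int\eta v$. It is invariant under translations, under $(x,v)\mapsto(-x,-v)$, and under $U(t,x)\mapsto U(-t,-x)$. We fix an integer $s\geq30$. A \emph{solution} is continuous in time with values in $H^s(\RR)^2$.

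\paragraph{The solitary waves.} There is $c_0>1$ such that~\eqref{WW} has travelling waves $Q_c(x-ct)$ for $1<|c|<c_0$, with $Q_c=(\eta_c,v_c)$ even and $Q_{-c}=(\eta_c,-v_c)$. We use the following classical description~\cite{FH,Be,PS}. Fix $M\geq1$ and write
\[ c=1+\tfrac12\e a,\qquad a\in[1/M,M],\qquad h=\sqrt\e,\qquad S_a(X)=a\sech^2\big(\tfrac12\sqrt{3a}\,X\big).\]
There is $d=d(M)\in(0,\sqrt{3/M}/2)$ such that, for every $n$ and $\e$ small,
\begin{equation}\label{sol}
Q_c(x)=\e\,\mathsf Q(hx),\qquad \big|\p_X^n\big(\mathsf Q-(S_a,S_a)\big)(X)\big|\leq C\e\,e^{-2d|X|}.
\end{equation}
Moreover $c\mapsto\cosh(dhx)Q_c\in H^n$ is of class $C^1$.

\begin{Definition}[Pure pairs]\label{def:pure}
A solution $U$ is a \emph{pure pair at $+\infty$}, with speeds $c_1,c_2$, if there are functions $x_1,x_2$ such that $|x_1(t)-x_2(t)|\to\infty$ and
\[ \big\|U(t)-Q_{c_1}(\cdot-x_1(t))-Q_{c_2}(\cdot-x_2(t))\big\|_{H^s}\to0\qquad\text{as }t\to+\infty .\]
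Pure pairs at $-\infty$ are defined in the same way.
\end{Definition}

In the three statements below, $a_\pm\in[1/M,M]$, $0<\e\leq\e_0(s,M)$, and
\[ c_\pm=\pm\big(1+\tfrac12\e a_\pm\big),\qquad \Sigma(t)=\sum_\pm Q_{c_\pm}(\cdot-c_\pm t),\qquad L=\lceil\log^2\e\rceil,\qquad T=L/h .\]

\paragraph{The collision.} The defect is described by the functions
\[ D_\pm=\pm3\sqrt{3a_\mp}\,\big(S_{a_\pm}-\tfrac47a_\pm\big)S_{a_\pm}' .\]
Let $\mathcal M$ be the set of all sums $\eta_{c_1}(\cdot-y_1)+\eta_{c_2}(\cdot-y_2)$ with $y_j\in\RR$, $c_j=1+\frac12\e b_j$ and $b_j\in[1/(2M),2M]$.

\begin{Proposition}[Description of the collision]\label{P:coll}
There is a solution $\Uin=(\eta_{\rm in},v_{\rm in})$ on $(-\infty,4T]$ with the following properties.
\begin{enumerate}[i.]
\item For $t\leq-T$, one has $\|\Uin(t)-\Sigma(t)\|_{H^s}\leq Ce^{-dh|t|/2}$.
\item There are $\theta_\pm=\sqrt{\e a_\mp/3}+O(\e^{3/2})$ such that, for $T\leq t\leq4T$ and $x_\pm=c_\pm t\mp\theta_\pm$,
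\[ \Big\|\Uin(t)-\sum_\pm\Big[Q_{c_\pm}(\cdot-x_\pm)+\e^3D_\pm\big(h(\cdot-x_\pm)\big)\,(1,\pm1)\Big]\Big\|_{H^s}\leq\e^{7/2}.\]
\item For $T\leq t\leq 4T$,
\[ \operatorname{dist}_{L^2}\big(\eta_{\rm in}(t),\mathcal M\big)^2=\frac{192\sqrt3}{245}\,a_+a_-\big(a_+^{7/2}+a_-^{7/2}\big)\,\e^{11/2}\,(1+o(1)).\]
\end{enumerate}
\end{Proposition}

The deformation is a phase shift which varies along the wave, as predicted in~\cite{SM}. We claim no novelty for the formal computation.

\paragraph{Rigidity and inelasticity.}
\begin{Proposition}[Uniqueness]\label{P:uniq}
Every pure pair at $-\infty$ with speeds $c_+,c_-$ coincides with a space-time translate of $\Uin$, wherever both are defined.
\end{Proposition}

Our main result is the following.

\begin{Theorem}[Inelasticity]\label{T:main}
There is $\delta_0>0$, depending only on $s$, with the following property. Let $U$ be a solution on $\RR$ such that $\sup_t\|U(t)\|_{H^s}\leq\delta_0$. If $U$ is a pure pair at $-\infty$ with speeds $c_+,c_-$, then it is not a pure pair at $+\infty$, for any speeds $c_1,c_2$ with $1<|c_j|<c_0$.
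\end{Theorem}

\begin{Remark}\label{R:ball}
The radius $\delta_0$ is independent of $\e$, while the waves have norm $O(\e^{3/4})$. The bound on $U$ is used only to exclude that the outgoing waves be delayed by a time larger than $2T$. For comparison, the delay in Proposition~\ref{P:coll} is $O(\sqrt\e)$.
\end{Remark}

\begin{Remark}
If $a_+=a_-$, then $\Uin$ is invariant under $(x,v)\mapsto(-x,-v)$. Its restriction to $x<0$ describes the reflection of a solitary wave by a wall, which is therefore inelastic as well.
\end{Remark}

Unless stated otherwise, $C$ and the implicit constants depend only on $s$, $M$ and the number of derivatives involved, and $o(1)$ refers to $\e\to0$. We decrease $\delta_0$, $c_0$ and $\e_0$ whenever needed.

\paragraph{Outline of the paper.} Section~\ref{S:tools} collects the properties of~\eqref{WW} that we need. Propositions~\ref{P:coll} and~\ref{P:uniq} are proved in Sections~\ref{S:coll} and~\ref{S:rigid}. Section~\ref{S:main} contains the proof of Theorem~\ref{T:main} and a short discussion.

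\section{The water waves system}\label{S:tools}

\subsection{Locality of the flux}
A \emph{weight} is a positive function $\omega$ whose logarithm is $\frac14$-Lipschitz. Let $(\vartheta_j)_{j\in\mathbb Z}$ be a partition of unity by integer translates of a smooth function supported in $(-1,1)$, and set
\[ \|u\|_{n,\omega}^2=\sum_j\omega(j)^2\|\vartheta_ju\|_{H^n}^2 .\]
Interpolating each term and using H\"older's inequality, one has
\begin{equation}\label{interp}
\|u\|_{n,\omega^\lambda}\leq C\|u\|_{n_0,\omega}^\lambda\|u\|_{H^{n_1}}^{1-\lambda},\qquad n=\lambda n_0+(1-\lambda)n_1,\quad 0\leq\lambda\leq1 .
\end{equation}

\begin{Lemma}\label{L:loc}
Let $3\leq n\leq s$. On the ball $\|U\|_{H^n}\leq\delta_0$, the map $F$ is analytic with values in $H^{n-2}$. For $1\leq k\leq3$ and any weights $\omega_1,\dots,\omega_k$,
\[ \|d^kF(U)(W_1,\dots,W_k)\|_{n-2,\,\omega_1\cdots\omega_k}\leq C\prod_{j=1}^k\|W_j\|_{n,\omega_j}.\]
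The same holds for the velocity field, pulled back to the strip $-1<z<0$ by $y=z+(1+z)\eta$ and measured in $L^2_zH^{n-2}_x$.
\end{Lemma}
\begin{proof}
Let $\Psi$ be the pull-back of the stream function, normalized by $\Psi=0$ at $z=-1$. Then $K(\eta)v=\Psi|_{z=0}$, and
\begin{equation}\label{ell}
\iint(I+\mathcal A)\nabla\Psi\cdot\nabla\varphi=\int v\,\varphi|_{z=0}\qquad\text{for all $\varphi$ vanishing at $z=-1$.}
\end{equation}
The matrix $\mathcal A$ is an analytic function of $(\eta,\eta_x,z)$ which vanishes for $\eta=\eta_x=0$. Let $\Psi_0$ be the solution for $\mathcal A=0$, and let $\mathbb P$ be the orthogonal projection onto the gradients of such $\varphi$. Then
\[ \nabla\Psi=\sum_{m\geq0}(-\mathbb P\mathcal A)^m\nabla\Psi_0 .\]
The lowest eigenvalue of $-\p_z^2$ with these boundary conditions is $\pi^2/4>1$. Hence $\mathbb P$ and $v\mapsto\nabla\Psi_0$ remain bounded after conjugation by $e^{\pm x}$, and they commute with $\p_x$. Their blocks between the supports of $\vartheta_j$ and $\vartheta_{j'}$ are thus $O(e^{-|j-j'|})$, so they are bounded for any product of at most three weights. Since $H^{n-1}$ is an algebra, the series and its differentials converge in the weighted spaces $L^2_zH^{n-1}_x$. Finally, $F$ is a local function of $\eta,\eta_x,v,K(\eta)v$ and $\p_xK(\eta)v$.
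\end{proof}

In particular, for small $W_1,W_2$ and any weight $\omega$,
\[ \|F(W_1+W_2)-F(W_1)-F(W_2)\|_{H^{n-2}}\leq C\|W_1\|_{n,\omega}\|W_2\|_{n,1/\omega}.\]
With $\omega=e^{\pm dhx}$ and~\eqref{sol}, this gives
\begin{equation}\label{cross}
\|\p_t\Sigma+\p_xF(\Sigma)\|_{H^1}\leq C\e^{3/2}e^{-dh|t|}.
\end{equation}

We also use two standard facts, valid for $\eta$ smooth and small and $|\alpha|\leq\frac14$, in Sobolev spaces with weight $1$ or $e^{-\alpha x}$. The iterated commutators of $\p_x$ with $G(\eta)$ have order one, and $e^{-\alpha x}G(\eta)e^{\alpha x}-G(\eta)$ has order zero. Indeed, the former are obtained by differentiating the coefficients of~\eqref{ell}, and conjugation only adds lower order terms to~\eqref{ell}.

\subsection{Existence and stability}
\begin{Proposition}[Harrop-Griffiths, Ifrim and Tataru]\label{P:HIT}
Let $N\geq12$ and $\delta\leq\delta_0$. Data with $\|U(t_0)\|_{H^{N+2}}\leq1$ and $\|U(t_0)\|_{H^{10}}<\delta$ generate a solution of~\eqref{WW}. It can be continued as long as $\|U(t)\|_{H^{10}}\leq\delta$, and during that time $\|U(t)\|_{H^N}\leq C_Ne^{C_N\delta|t-t_0|}$.
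\end{Proposition}
This is a weak form of~\cite[Theorems 1 and 2]{HIT}. In holomorphic coordinates, these state that data of size $\delta$ in a fixed low norm give solutions on a time interval of length $\gtrsim\delta^{-2}$, on which every higher norm is bounded by a constant times its initial value plus $\delta$. One iterates this bound and changes coordinates at both ends, at the cost of one derivative each time.

We now turn to the linearized equations. By the shape derivative formula for $G$~\cite[Chapter 3]{La13}, a perturbation $(\zeta,\p_x\dot\psi)$ of $U$, written with the good unknown $\phi=\dot\psi-B\zeta$, satisfies
\begin{equation}\label{lin}
\p_t\zeta+\p_x(V\zeta)-G(\eta)\phi=r_1,\qquad\p_t\phi+V\p_x\phi+\fa\zeta=r_2,
\end{equation}
where $\fa=1+B_t+VB_x$ and $r_1,r_2$ are source terms. Set
\[ E=\int\big(\fa\zeta^2+\phi\,G(\eta)\phi\big)\approx\|\zeta\|_{L^2}^2+\|\phi_x\|_{H^{-1/2}}^2 .\]

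\begin{Lemma}\label{L:lin}
Let $\eta,V,\fa$ be any functions such that $|V|\leq2$ and $\eta,\eta_x,\eta_t,V_x,\fa-1,\fa_t$ are bounded by $\delta\ll1$ in $W^{1,\infty}_x$. Then smooth solutions of~\eqref{lin} satisfy
\[ \Big|\frac{dE}{dt}-2\int\big(\fa\zeta r_1+r_2\,G(\eta)\phi\big)\Big|\leq C\delta E .\]
\end{Lemma}
\begin{proof}
The vector field $\big(V,\frac{1+y}{1+\eta}(\eta_t+V\eta_x)\big)$ transports $\Omega$, and its gradient is $O(\delta)$. The quantity $\int\phi\,G\phi$ is the least Dirichlet integral of an extension of $\phi$. Transporting the minimizer, we find
\[ \frac d{dt}\int\phi\,G\phi=2\int(\phi_t+V\phi_x)\,G\phi+O(\delta)\int\phi\,G\phi .\]
On the other hand, $\frac d{dt}\int\fa\zeta^2=2\int\fa\zeta(G\phi+r_1)+O(\delta)\int\zeta^2$. Add the two identities.
\end{proof}

\begin{Lemma}[Stability]\label{L:stab}
Let $U$ solve~\eqref{WW} and let $\p_t\tilde U+\p_xF(\tilde U)=R$. If $U$ and $\tilde U$ are bounded by $\delta\leq\delta_0$ in $H^{10}$ on $[t_0,t]$, then
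\[ \|(\tilde U-U)(t)\|_{H^{-1}}\leq Ce^{C\delta(t-t_0)}\Big(\|(\tilde U-U)(t_0)\|_{H^1}+\int_{t_0}^t\|R\|_{H^1}\Big).\]
\end{Lemma}
\begin{proof}
The difference $W=\tilde U-U$ solves the equation linearized at $U$, with source $R$ plus a quadratic term. By Lemma~\ref{L:loc}, the latter is bounded in $H^1$ by
\[ C\|W\|_{H^4}^2\leq C\|W\|_{H^{-1}}\|W\|_{H^9}\leq C\delta\|W\|_{H^{-1}}.\]
Since $\|W\|_{H^{-1}}\lesssim\sqrt E\lesssim\|W\|_{H^1}$, the result follows from Lemma~\ref{L:lin} and Gronwall's lemma.
\end{proof}

\subsection{Linear stability of the solitary waves}
Let $A_c=\p_x\big(c-dF(Q_c)\big)$. For $\alpha>0$ we write $|W|_n=\|e^{-\alpha x}W\|_{H^n}$.

\begin{Proposition}[Pego and Sun~\cite{PS}]\label{P:PS}
Fix $\hat\alpha>0$ small enough. Let $c>1$ be close enough to $1$, and set $\alpha=\hat\alpha(1-c^{-2})^{1/2}$. There is a projection $\Pi$ onto the span of $\p_xQ_c$ and $\p_cQ_c$, which is bounded for $|\cdot|_1$ and commutes with $A_c$, and there are $C_c,\beta_c>0$, such that
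\[ |e^{-tA_c}W|_{-1}\leq C_ce^{-\beta_ct}|W|_1\qquad\text{if }t\geq0\text{ and }\Pi W=0 .\]
\end{Proposition}
The theorem in~\cite{PS} is stated forward in time, for $e^{\alpha x}(\zeta,\phi)\in L^2\times H^{1/2}$, with $\Pi$ the symplectic projection. The version above follows from the symmetry $(t,x)\mapsto(-t,-x)$, and from the invertibility of $\p_x$ in the weighted scale. We shall not need any uniformity in $c$.

\section{The collision; proof of Proposition~\ref{P:coll}}\label{S:coll}

\subsection{Formal approach}\label{S:formal}
Write $U=\e\,(p+q,p-q)(\tau,X)$ with $\tau=ht$, $X=hx$. In this subsection, $O(\e^k)$ is meant in $H^n_X$ for every fixed $n$, uniformly in $\tau$. For bounded families $\mathsf U=(\mathsf n,\mathsf v)$ of smooth profiles, the long wave expansion of the Dirichlet-Neumann operator~\cite[Section 3.6]{La13} gives
\begin{align*}
\e^{-1}F_1(\e\mathsf U(h\cdot))&=\mathsf v+\e\big(\mathsf n\mathsf v+\tfrac13\mathsf v_{XX}\big)+\e^2\big((\mathsf n\mathsf v_X)_X+\tfrac2{15}\p_X^4\mathsf v\big)+O(\e^3),\\
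\e^{-1}F_2(\e\mathsf U(h\cdot))&=\mathsf n+\tfrac12\e\,\mathsf v^2-\tfrac12\e^2\mathsf v_X^2+O(\e^3).
\end{align*}
With $\mathsf n=p+q$ and $\mathsf v=p-q$, the equation for $p$ is therefore
\begin{multline}\label{peq}
p_\tau+p_X+\e\,\p_X\Big(\tfrac34p^2-\tfrac12pq-\tfrac14q^2+\tfrac16(p-q)_{XX}\Big)\\
+\e^2\p_X\Big(\tfrac12(\mathsf n\mathsf v_X)_X-\tfrac14\mathsf v_X^2+\tfrac1{15}\p_X^4\mathsf v\Big)=O(\e^3).
\end{multline}
The equation for $q$ follows by the symmetry $(X,p,q)\mapsto(-X,q,p)$.

\paragraph{The decoupled waves.} Let $\xi_\pm=X-c_\pm\tau$ and $\p_\pm=\p/\p\xi_\pm$. Then
\[ \p_X=\p_++\p_-,\qquad\p_\tau+\p_X=2\p_-+\tfrac12\e(a_-\p_--a_+\p_+).\]
Let $f(\xi_+)$ be the exact $p$-component of the right-going solitary wave, and $g(\xi_-)$ the exact $q$-component of the left-going one. By~\eqref{sol} and the travelling wave equations, their other components are $\e\tilde f+O(\e^2)$ and $\e\tilde g+O(\e^2)$, where
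\[ \tilde f=\tfrac18f^2+\tfrac1{12}f'',\qquad\tilde g=\tfrac18g^2+\tfrac1{12}g'' .\]
In addition,
\begin{equation}\label{ode}
\tfrac16f''+\tfrac34f^2-\tfrac12a_+f=O(\e).
\end{equation}
We set
\[ I(\xi_+)=-\int_{\xi_+}^\infty f,\qquad J(\xi_-)=\int_{-\infty}^{\xi_-}g,\qquad m=\int_\RR g=4\sqrt{a_-/3}+O(\e).\]

\paragraph{The coupling correctors.} We define $\Uapp$ by adding $\e(p_1,q_1)+\e^2(p_2,q_2)$ to the $(p,q)$-components of $\Sigma$. Each solitary wave satisfies~\eqref{peq}, so only coupling terms remain. At order $\e$ we obtain $2\p_-p_1=\frac12\p_X(fg)$ and the symmetric equation. The solutions which vanish before the collision are
\[ p_1=\tfrac14(f'J+fg),\qquad q_1=\tfrac14(Ig'+fg).\]
At order $\e^2$ we obtain $2\p_-p_2=\mathcal S$, where
\begin{align*}
\mathcal S={}&\tfrac12(a_+\p_+-a_-\p_-)p_1-\p_X\Big[\tfrac32f\tilde g-\tfrac12\tilde fg+\tfrac12(3f-g)p_1-\tfrac12(f+g)q_1\Big]\\
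&-\p_X\Big[\tfrac16\p_X^2(p_1-q_1)+\tfrac12(f''g+f'g'-fg'')\Big].
\end{align*}
Expanding the derivatives, we find
\[ \mathcal S=\tfrac14J\,\p_+^2\big(\tfrac12a_+f-\tfrac34f^2-\tfrac16f''\big)+\tfrac12I\tilde g''+\mathcal S_0 .\]
Here $\mathcal S_0$ is a finite sum of products of an exponentially localized function of $\xi_+$ by an exponentially localized function of $\xi_-$. The first term of $\mathcal S$ is the only one that could cause secular growth, and it is $O(\e)$ by~\eqref{ode}. We therefore set
\[ p_2=\tfrac14I\tilde g'+\tfrac12\int_{-\infty}^{\xi_-}\mathcal S_0\,d\xi_- ,\]
and define $q_2$ by symmetry. All four correctors are bounded in $H^n_X$ uniformly in $\tau$, and $\Uapp$ satisfies the scaled equations up to $O(\e^3)$.

\paragraph{The outgoing waves.} Modulo constant multiples of $f'$, the contributions to $\int_\RR\mathcal S_0\,d\xi_-$ are as follows.
\[
\begin{array}{l|l}
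\text{term of }\mathcal S&\text{contribution}\\ \hline
\frac12(a_+\p_+-a_-\p_-)p_1,\quad-\frac32\p_X(f\tilde g),\quad\frac12\p_X(gq_1)&0\\[2pt]
\frac12\p_X(\tilde fg)&\frac18mff'+\frac1{24}mf'''\\[2pt]
-\frac32\p_X(fp_1)=-\frac38\p_X(ff'J+f^2g)&-\frac98mff'\\[2pt]
\frac12\p_X(gp_1)=\frac18\p_X(f'gJ+fg^2)&\frac1{16}m^2f''\\[2pt]
\frac12\p_X(fq_1)=\frac18\p_X(f^2g+fIg')&\frac14mff'\\[2pt]
-\frac16\p_X^3(p_1-q_1)=-\frac1{24}\p_X^3(f'J-Ig')&-\frac18mf'''\\[2pt]
-\frac12\p_X(f''g+f'g'-fg'')&-\frac12mf'''
\end{array}
\]
Their sum is $\frac1{16}m^2f''-\frac34mff'-\frac7{12}mf'''$. By~\eqref{ode}, $f'''=3a_+f'-9ff'+O(\e)$. Hence, as $\xi_-\to+\infty$,
\[ p_1\to\tfrac m4f',\qquad q_1\to0,\qquad p_2\to\tfrac{m^2}{32}f''+\tfrac94m\big(f-\tfrac47a_+\big)f'+\lambda f'+O(\e),\qquad q_2\to\tfrac m4\tilde f',\]
for some bounded constant $\lambda$. The term $\frac94m(f-\frac47a_+)f'$ equals $D_++O(\e)$. The other terms form, up to $O(\e^3)$, the Taylor expansion of the solitary wave evaluated at $\xi_++\e m/4+\e^2\lambda$. The left-going wave is obtained by symmetry.

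All these limits are reached exponentially fast, and $e^{-cL}$ is smaller than any power of $\e$ for fixed $c>0$. Scaling back multiplies $L^2$ norms by $\e^{3/4}$. We have proved the following.

\begin{Lemma}\label{L:app}
For every fixed $n$, one has $\|\Uapp\|_{H^n}\leq C\e^{3/4}$,
\[ \|\p_t\Uapp+\p_xF(\Uapp)\|_{H^1}\leq Ch\,\e^{15/4},\qquad\|(\Uapp-\Sigma)(-T)\|_{H^n}\leq C\e^{15/4}.\]
For $T\leq t\leq4T$, the function $\Uapp(t)$ differs from the sum in Proposition~\ref{P:coll}.ii by $O(\e^{15/4})$ in $H^n$.
\end{Lemma}

\subsection{Rigorous justification}
Let $N=20s$ and $\delta=C_1\e^{3/4}$, where $C_1$ is such that $\Sigma$ and $\Uapp$ are bounded by $\delta/2$ in $H^{10}$. The essential point is that $\delta=o(h)$. The growth rates in Proposition~\ref{P:HIT} and Lemma~\ref{L:stab} are thus negligible compared with the decay rate in~\eqref{cross}.

\paragraph{Before the collision.} For $n\geq L$, let $t_n=-n/h$, and let $U_n$ be the solution with $U_n(t_n)=\Sigma(t_n)$. We claim that $U_{n+1}$ exists and is bounded by $\delta$ in $H^{10}$ on $[t_{n+1},-T]$, and that
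\begin{equation}\label{cauchy}
\sup_{[t_{n+1},t_n]}\|U_{n+1}-\Sigma\|_{H^N}+\sup_{[t_n,-T]}\|U_{n+1}-U_n\|_{H^N}\leq Ce^{-dn/2}.
\end{equation}
We argue by induction on $n$ and by continuity in time. As long as $\|U_{n+1}\|_{H^{10}}\leq\delta$, Proposition~\ref{P:HIT} gives $\|U_{n+1}\|_{H^{10N}}\leq Ce^{dn/100}$, and the same bound holds for $U_n$.

On $[t_{n+1},t_n]$, Lemma~\ref{L:stab} and~\eqref{cross} bound $U_{n+1}-\Sigma$ by $Ce^{-dn}$ in $H^{-1}$. By interpolation, it is bounded by $Ce^{-3dn/4}$ in $H^N$. On $[t_n,-T]$, Lemma~\ref{L:stab} then bounds $U_{n+1}-U_n$ by $Ce^{-2dn/3}$ in $H^{-1}$. Interpolating again, we obtain~\eqref{cauchy}. Summing these estimates gives
\[ \|U_{n+1}(t)-\Sigma(t)\|_{H^N}\leq Ce^{-dh|t|/2}\leq\delta/4 ,\]
which closes the argument. By~\eqref{cauchy}, $U_n$ converges in $H^N$ to a solution $\Uin$ on $(-\infty,-T]$ satisfying the same bound. This proves~i.

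\paragraph{During the collision.} Note that $\delta T=o(1)$. For $t\in[-T,4T]$, as long as $\|\Uin\|_{H^{10}}\leq\delta$, Proposition~\ref{P:HIT} and Lemmas~\ref{L:stab} and~\ref{L:app} give
\[ \|\Uin\|_{H^{N-2}}\leq C,\qquad\|\Uin-\Uapp\|_{H^{-1}}\leq CL\,\e^{15/4}.\]
Since $(s+1)/(N-1)<1/15$, interpolation yields $\|\Uin-\Uapp\|_{H^s}\leq\frac12\e^{7/2}$. The solution therefore reaches $t=4T$, and~ii follows from Lemma~\ref{L:app}.

\paragraph{Size of the defect.} The integrals of $\sech^{2k}$ over $\RR$ are $\frac43,\frac{16}{15},\frac{32}{35},\frac{256}{315}$ for $k=2,3,4,5$. Using $(S_a')^2=3S_a^2(a-S_a)$, we deduce
\[ \int D_\pm S_{a_\pm}'=0,\qquad\|D_\pm\|_{L^2}^2=\frac{192\sqrt3}{245}\,a_\mp a_\pm^{9/2}.\]
Together with~ii, this gives the upper bound in~iii.

Conversely, consider an element of $\mathcal M$ at distance $O(\e^{11/4})$ from $\eta_{\rm in}(t)$, and use scaled variables. By~\eqref{sol}, its two waves have, after relabelling, parameters $a_\pm+o(1)$ and centers $hx_\pm+Y_\pm$ with $Y_\pm=o(1)$. Restrict the difference to $|X-hx_\pm|\leq L/2$, where the other waves are negligible, and take its odd part about $hx_\pm$. Solitary profiles are even, so this odd part is
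\[ \e^2D_\pm+Y_\pm\big(S_{a_\pm}'+o(1)\big)+o(\e^2)\qquad\text{in }L^2 .\]
By orthogonality, its norm is at least $\e^2\|D_\pm\|_{L^2}(1-o(1))$. This proves the lower bound, and Proposition~\ref{P:coll}.\hfill$\square$

\section{Rigidity; proof of Proposition~\ref{P:uniq}}\label{S:rigid}

The main step is the following.

\begin{Proposition}\label{P:rate}
Let $U$ be a pure pair at $+\infty$ with speeds $c_+,c_-$. There are $y_\pm\in\RR$, and $\gamma_1>0$ depending only on $M$, such that
\[ \Big\|U(t)-\sum_\pm Q_{c_\pm}(\cdot-c_\pm t-y_\pm)\Big\|_{H^1}=O(e^{-\gamma_1ht})\qquad\text{as }t\to+\infty .\]
\end{Proposition}

In this section $\e$ is fixed, $t$ is large, and $o(1)$ refers to $t\to+\infty$. Constants may depend on $\e$ and $U$, except those written $C_M$. Only the exponential rates need to be tracked.

\paragraph{Strategy of the proof.} Solitary waves are supersonic, so energy cannot cross outwards the lines of speed $\pm\sigma$, for $1<\sigma<|c_\pm|$. Since no energy is left between the waves at $t=+\infty$, there is exponentially little at finite times. We may then separate the two waves and apply Proposition~\ref{P:PS} backwards from $t=+\infty$. This use of monotonicity follows Martel and Merle~\cite{MM01,Ma}, with the energy density as in Mizumachi's work on lattices~\cite{Mi}. Weighted estimates for solitary waves go back to~\cite{PW}. Derivatives are recovered by a damping estimate, as for viscous shocks~\cite{MZ}.

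\paragraph{The trajectories.} Let $x_\pm$ be as in Definition~\ref{def:pure}. Apply Lemma~\ref{L:stab} on $[t,t+1]$ to $U$ and to the sum of the two travelling waves issued from $x_\pm(t)$. This gives $x_\pm(t+t')-x_\pm(t)-c_\pm t'\to0$, uniformly for $t'\in[0,1]$. Interpolating linearly between integer times, we may assume that $\dot x_\pm\to c_\pm$.

\subsection{The region between the waves}
Let $\varrho(t,x)=\min\big(x_+(t)-x,\,x-x_-(t)\big)$.

\begin{Lemma}\label{L:between}
There is $b=\hat bh$, with $0<\hat b\leq d$ depending only on $M$, such that
\[ \|\vartheta_jU(t)\|_{H^{14}}\leq Ce^{-b\varrho(t,j)}\qquad\text{for }x_-(t)\leq j\leq x_+(t).\]
\end{Lemma}
\begin{proof}
The energy density $e=\frac12\eta^2+\frac12\int_{-1}^\eta|\nabla\Phi|^2dy$ satisfies
\[ \p_te=\p_x\int_{-1}^\eta\Phi_x\Phi_t\,dy .\]
Here $\Phi_t$ is harmonic, has zero normal derivative at the bottom, and equals $-\eta-\frac12|\nabla\Phi|^2$ at the surface.

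Let $\nu>0$. By Lemma~\ref{L:loc} and elliptic regularity, there is $R_\nu$ such that, for large $t$, the functions $\eta,\eta_x,\eta_{xx},\nabla\Phi,\nabla^2\Phi$ are bounded by $\nu$ outside the set $Z=\{\min_\pm|x-x_\pm(t)|\leq R_\nu\}$.

We first estimate the flux. Let $w(x)>0$ satisfy $|w^{(k)}|\leq C_M\kappa^kw$ for $k=1,2$, with $\kappa\leq1$. The function $\mu=\frac12w\big((1+\eta)^2-(1+y)^2\big)$ is nonnegative in $\Omega$ and vanishes at the surface, and $\mu_y=0$ at the bottom. Green's formula gives
\[ 0\leq\iint_\Omega\mu\,\Delta(\Phi_t^2)=\iint_\Omega\Phi_t^2\,\Delta\mu+\int w\,(1+\eta)(1+\eta_x^2)\,\Phi_t^2|_{y=\eta}\,dx .\]
Outside $Z$ one has $\Delta\mu=-w(1+O(\kappa^2+\nu))$. There one also has $|\nabla\Phi|^4|_{y=\eta}\leq C_M\nu^2e$, by integrating $\p_y|\nabla\Phi|^2$ in $y$, and hence $\Phi_t^2|_{y=\eta}\leq\eta^2+C_M\nu e$. Using $2|\Phi_x\Phi_t|\leq\Phi_x^2+\Phi_t^2$, we deduce
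\begin{equation}\label{flux}
\Big|\iint_\Omega w\,\Phi_x\Phi_t\Big|\leq\big(1+C_M(\kappa^2+\nu)\big)\int we+C\sup_Zw .
\end{equation}

Let $\sigma=1+\e/(4M)$. Choose $\kappa=4\hat bh$ and $\nu$ so that $C_M(\kappa^2+\nu)\leq\sigma-1$. Fix a large $t$ and $r\geq0$. For $t'\geq t$, set
\[ X_\pm=x_\pm(t)\mp r\pm\sigma(t'-t),\qquad\ell(x)=(1+e^{\kappa x})^{-1},\qquad\varphi=\ell(x-X_+)\,\ell(X_--x).\]
Then $\p_{t'}\varphi=\sigma(w_++w_-)$ and $\p_x\varphi=w_--w_+$, where
\[ w_+=-\ell'(x-X_+)\,\ell(X_--x),\qquad w_-=-\ell(x-X_+)\,\ell'(X_--x).\]
Both functions are admissible in~\eqref{flux} and bounded by $\varphi$. Since $\pm\dot x_\pm-\sigma\geq\e/(8M)$, we obtain
\[ \frac d{dt'}\int\varphi e\geq-C\sup_Z\varphi\geq-Ce^{-\kappa r}e^{-\kappa\e(t'-t)/(8M)} .\]
As $t'\to\infty$, the energy concentrates near $x_\pm(t')$, where $\varphi\to0$. Thus $\int\varphi e\to0$, and at time $t$ one has $\int\varphi e\leq Ce^{-\kappa r}$.

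Take $r=\varrho(t,j)$, so that $\varphi$ is bounded below on $[j-2,j+2]$. The trace and Poincar\'e inequalities give $\|\vartheta_jU\|_{H^{-1}}\leq Ce^{-\kappa\varrho/2}$. We conclude by interpolation with the bound in $H^{30}$.
\end{proof}

\subsection{Exponential convergence of each wave}
By symmetry it suffices to treat the right-going wave.

\paragraph{Separation.} Let $\chi$ be smooth, with $\chi=0$ for $x\leq0$ and $\chi=1$ for $x\geq1$. Then $\p_t(\chi U)+\p_xF(\chi U)=R$, where
\[ R=(1-\chi)\,\p_xF(\chi U)+\chi\,\p_x\big(F(\chi U)-F(U)\big).\]
One has $\varrho\geq t/2$ for $|x|\leq t/2$. By Lemma~\ref{L:between},
\[ \|\chi U\|_{14,e^{-bx}}+\|(1-\chi)U\|_{14,e^{bx}}\leq Ce^{-bt/2}.\]
Lemma~\ref{L:loc} and the supports of the two terms of $R$ then give $\|R\|_{11,e^{b|x|}}\leq Ce^{-bt/2}$.

We apply Proposition~\ref{P:PS} with the speed $c_+$, and with $\hat\alpha=\hat\alpha(M)$ such that $\alpha\leq b/8$. Note that $\alpha\geq h/C_M$. We set $\gamma=b/4$.

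\paragraph{Modulation.} For $0\leq x\leq x_+(t)$ one has $\varrho\geq\frac12(x_+-x)$. Hence $(\chi U)(t,\cdot+x_+(t))$ converges to $Q_{c_+}$ in $H^s$ and, by Lemma~\ref{L:between}, for $|\cdot|_{14}$ as well. By the implicit function theorem there are $C^1$ functions $X(t)=x_+(t)+o(1)$ and $c(t)=c_++o(1)$ such that
\[ W=(\chi U)(t,\cdot+X(t))-Q_{c(t)}\qquad\text{satisfies}\qquad\Pi W=0,\quad|W|_{14}+\|W\|_{H^s}=o(1).\]
Since $F(Q_c)=cQ_c$, one has
\begin{equation}\label{Weq}
\p_tW=A_cW+(\dot X-c)\,\p_xQ_c-\dot c\,\p_cQ_c+\mathcal G,
\end{equation}
where
\[ \mathcal G=(\dot X-c)\,\p_xW-\p_x\big(F(Q_c+W)-F(Q_c)-dF(Q_c)W\big)+R(\cdot+X).\]
The last term of $\mathcal G$ is $O(e^{-\gamma t})$ for $|\cdot|_6$. To estimate the quadratic term, we split the weight between its two factors. By Lemma~\ref{L:loc} and~\eqref{interp}, it is bounded for $|\cdot|_6$ by
\[ C\|W\|_{9,e^{-\alpha x/2}}^2\leq C|W|_0\,\|W\|_{H^{18}}=o(1)|W|_0 .\]
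Moreover $|(A_c-A_{c_+})W|_1=o(1)|W|_4$. Apply $\Pi$ to~\eqref{Weq} and use $\Pi A_{c_+}W=0$. We obtain
\begin{equation}\label{mod}
|\dot X-c|+|\dot c|+|\mathcal G|_6\leq o(1)|W|_4+Ce^{-\gamma t}.
\end{equation}
Let $Y(t)=\sup_{t'\geq t}|W(t')|_4$. Write Duhamel's formula for $A_{c_+}$ between $t$ and $t'$, and let $t'\to\infty$. Proposition~\ref{P:PS} and~\eqref{mod} give
\begin{equation}\label{low}
\sup_{t'\geq t}|W(t')|_{-1}\leq o(1)Y(t)+Ce^{-\gamma t}.
\end{equation}

\paragraph{Damping estimate.} Let $(V_c,B_c)$ be the surface velocity of $Q_c$. Write $W=(\zeta,W_2)$ and $\phi=\int_{-\infty}^xW_2-B_c\zeta$. The primitive is a bounded operator in our weighted spaces. Equation~\eqref{Weq} then takes the form~\eqref{lin}, with
\[ \eta=\eta_c,\qquad V=V_c-c,\qquad\fa=1+(V_c-c)B_c' ,\]
and~\eqref{mod} gives $|r_1|_5+|r_2|_{11/2}\leq o(1)|W|_4+Ce^{-\gamma t}$.

The pair $(\tilde\zeta,\tilde\phi)=e^{-\alpha x}\p_x^5(\zeta,\phi)$ solves the same system with right-hand side
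\[ \big(\alpha c-\alpha V_c-5V_c'\big)(\tilde\zeta,\tilde\phi)+(\tilde r_1,\tilde r_2).\]
By the Leibniz rule and the facts stated after~\eqref{cross},
\[ \|\tilde r_1\|_{L^2}+\|\tilde r_2\|_{H^{1/2}}\leq C\big(|\zeta|_{9/2}+|\phi|_5+|r_1|_5+|r_2|_{11/2}\big).\]
Let $E$ be the energy of $(\tilde\zeta,\tilde\phi)$. By interpolation, for every $\nu>0$,
\[ |W|_4\leq C\big(\sqrt E+|W|_{-1}\big),\qquad|\zeta|_{9/2}+|\phi|_5\leq\nu\sqrt E+C_\nu|W|_{-1}.\]
Lemma~\ref{L:lin} applies with $\delta=C_M\e^{3/4}$, which is small compared with $\alpha$. Choosing $\nu$ small, we obtain
\[ \frac{dE}{dt}\geq\alpha E-C|W|_{-1}^2-o(1)|W|_4^2-Ce^{-2\gamma t}.\]
Since $E$ is bounded, we may integrate from $+\infty$. This gives
\[ Y(t)\leq C\sup_{t'\geq t}|W(t')|_{-1}+o(1)Y(t)+Ce^{-\gamma t}.\]
Together with~\eqref{low}, it yields $Y(t)\leq Ce^{-\gamma t}$. By~\eqref{mod}, there is $y_+\in\RR$ such that
\[ |c(t)-c_+|+|X(t)-c_+t-y_+|\leq Ce^{-\gamma t}.\]

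\paragraph{Completion of the proof.} It remains to remove the weight. One has $|\frac d{dt}H(\chi U)|\leq C\|R\|_{L^2}$, and $H(\chi U)\to H(Q_{c_+})$. Hence $H(Q_c+W)=H(Q_c)+O(e^{-\gamma t})$. On the other hand, by Lemma~\ref{L:loc},
\[ |H(Q_c+W)-H(Q_c)-H(W)|\leq C\|Q_c\|_{3,e^{\alpha x}}|W|_4\leq Ce^{-\gamma t}.\]
Thus $\|W\|_{H^{-1}}^2\leq CH(W)\leq Ce^{-\gamma t}$. By interpolation, $\|W\|_{H^1}\leq Ce^{-\gamma t/4}$. The same argument applies to $(1-\chi)U$, and Proposition~\ref{P:rate} follows.

Now let $U$ be a pure pair at $-\infty$ with speeds $c_\pm$. Apply Proposition~\ref{P:rate} to $U(-t,-x)$. After a space-time translation, which brings the crossing of the two asymptotic trajectories to the origin, we get
\[ \|(U-\Uin)(t_0)\|_{H^1}=O(e^{-\gamma_2h|t_0|})\qquad\text{as }t_0\to-\infty ,\]
with $\gamma_2=\min(\gamma_1,d/2)$. Near $-\infty$, both solutions are bounded by $C_M\e^{3/4}=o(h)$ in $H^{10}$, where $o$ now refers to $\e\to0$. Letting $t_0\to-\infty$ in Lemma~\ref{L:stab} shows that they coincide near $-\infty$. By the same lemma and continuity, they coincide wherever both are defined. Proposition~\ref{P:uniq} is proved.\hfill$\square$

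\section{Inelasticity; proof of Theorem~\ref{T:main}}\label{S:main}

\subsection{A monotone quantity}
We must rule out that the waves turn around and collide again much later. For this we use the momentum density, in the spirit of the Morawetz inequality of~\cite{AIT}.

\begin{Lemma}\label{L:mono}
Let $\varphi(x)=\tanh(x/R_0)$, where $R_0$ is a large absolute constant. Along any solution bounded by $\delta_0$ in $H^s$, the quantity
\[ \mathcal I=\int\varphi\,\eta v-\frac14\int\varphi'\,\eta\,(1-\p_x^2)^{-1}v_x \]
is nondecreasing.
\end{Lemma}
\begin{proof}
Let $\mathcal N=F_2-\eta=\frac12(V^2-B^2)+VB\eta_x$. Using $\eta_t=B-V\eta_x$ and $v=V+B\eta_x$, one has
\[ \eta_x\mathcal N+\eta_tv=VB-\tfrac12(V^2-B^2)\eta_x=-\tfrac12\p_x\int_{-1}^\eta(\Phi_x^2-\Phi_y^2)\,dy .\]
Therefore
\[ \p_t(\eta v)+\p_x\Big(\tfrac12\eta^2+\eta\mathcal N+\tfrac12\int_{-1}^\eta(\Phi_x^2-\Phi_y^2)\,dy\Big)=0 .\]
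Every term of $d\mathcal I/dt$ thus carries the factor $\varphi'=\omega^2/R_0$, where $\omega=\sech(x/R_0)$. By Lemma~\ref{L:loc} and~\eqref{interp}, the cubic and higher terms of $R_0\,d\mathcal I/dt$ are bounded by
\[ C\|U\|_{4,\omega^{2/3}}^3\leq C\|U\|_{-1,\omega}^2\|U\|_{H^{14}}\leq C\delta_0\|\omega U\|_{H^{-1}}^2 .\]

The quadratic terms involve only the multipliers $(1+k^2)^{-1}$, $\tanh k/k$, $\cosh((1+y)k)/\cosh k$ and $\sinh((1+y)k)/\cosh k$. These are analytic in a strip, and $|\omega^{(j)}|\leq C_jR_0^{-j}\omega$. Commuting them, and $\p_x$, with $\omega$ therefore costs $CR_0^{-1}(\|\omega\eta\|_{L^2}^2+\|\omega v\|_{H^{-1/2}}^2)$. What remains is
\[ \int\Big(\frac12-\frac{k^2}{4(1+k^2)}\Big)|\widehat{\omega\eta}|^2\,dk+\int\Big(\frac{\sech^2k}2+\frac{k\tanh k}{4(1+k^2)}\Big)|\widehat{\omega v}|^2\,dk .\]
This is bounded below by a positive multiple of $\|\omega\eta\|_{L^2}^2+\|\omega v\|_{H^{-1/2}}^2$. It suffices to take $R_0$ large and $\delta_0$ small.
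\end{proof}

\subsection{Completion of the proof}
Suppose that $U$ is a pure pair at both ends. By Proposition~\ref{P:uniq}, we may assume that $U=\Uin$ for $t\leq4T$.

By~\eqref{sol}, as $|c|\to1$, both $H(Q_c)$ and $\operatorname{sign}(c)P(Q_c)$ are equivalent to the same positive multiple of $(|c|-1)^{3/2}$. Conservation of $H+P$ and $H-P$ then shows that one outgoing wave moves in each direction, with parameters $a_\pm'=a_\pm+o(1)$.

We apply Proposition~\ref{P:uniq} to $U(-t,-x)$, with $2M$ in place of $M$. There is $(t^*,x^*)$ such that
\[ U(t^*-t,\,x^*-x)=\Uin'(t,x)\qquad\text{for }t\leq4T,\]
where $\Uin'$ is the solution of Proposition~\ref{P:coll} with parameters $a'_\pm$.

\emph{Case $t^*\leq2T$.} Then $t^*-4T\leq-2T$. By Proposition~\ref{P:coll}.i for $\Uin'$, the surface of $U(4T)$ lies within $Ce^{-dL}$ of $\mathcal M$, for some $d=d(2M)>0$. This contradicts Proposition~\ref{P:coll}.iii for $\Uin$.

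\emph{Case $t^*>2T$.} Let $\pi_\pm=\int S_{a_\pm}^2$. We evaluate $\mathcal I$ at the times $T<t^*-T$ with Proposition~\ref{P:coll}.ii. At both times the second term of $\mathcal I$ is $O(h\e^{3/2})$. At time $T$, the right-going wave lies in $x>0$ and the left-going wave in $x<0$, each at distance about $T$ from the origin. Hence
\[ \mathcal I(T)=\e^{3/2}\big(\pi_++\pi_-+o(1)\big).\]
At time $t^*-T$, the right-going wave lies to the left of $x^*$ and the left-going wave to its right. Since $\varphi$ is increasing and $|\varphi|\leq1$,
\[ \mathcal I(t^*-T)\leq\e^{3/2}\big(\varphi(x^*)(\pi_+-\pi_-)+o(1)\big)\leq\e^{3/2}\big(|\pi_+-\pi_-|+o(1)\big).\]
This contradicts Lemma~\ref{L:mono}, and Theorem~\ref{T:main} is proved.\hfill$\square$

\subsection{Discussion}
The coefficient of the defect has a simple heuristic explanation, which is not used above but gives a check on Section~\ref{S:formal}. According to shallow water theory, a left-going wave of local height $\e g$ multiplies the depth by $1+\e g$. It multiplies the height of a right-going wave by $1+\e g/2$ and its length by $1-\e g/4$. The ratio of nonlinearity to dispersion, which is height times length squared over depth cubed, is thus multiplied by $1-3\e g$ during the crossing. This adds $-\frac12\e^2gf'''$ to $p_\tau$. Integrating in time gives $-\frac14\e^2mf'''$, which equals $\frac94\e^2mff'$ modulo $f'$.

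Our results do not say that $\Uin$ is global, nor do they describe it for $t>4T$. One expects that it resolves into two slightly smaller solitary waves followed by a dispersive tail. Proving this would require a global theory for~\eqref{WW} near solitary waves. Overtaking collisions, which take place on the much longer KdV time scale, are also outside the scope of our method.

\begin{thebibliography}{99}\small
\bibitem{AIT} T. Alazard, M. Ifrim and D. Tataru, A Morawetz inequality for water waves, \emph{Amer. J. Math.} 144 (2022).
\bibitem{Ba} D. Bambusi, Hamiltonian studies on counter-propagating water waves, \emph{Water Waves} 3 (2021).
\bibitem{Be} J. T. Beale, The existence of solitary water waves, \emph{Comm. Pure Appl. Math.} 30 (1977).
\bibitem{BCL} J. L. Bona, T. Colin and D. Lannes, Long wave approximations for water waves, \emph{Arch. Ration. Mech. Anal.} 178 (2005).
\bibitem{By} J. G. B. Byatt-Smith, The reflection of a solitary wave by a vertical wall, \emph{J. Fluid Mech.} 197 (1988).
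\bibitem{CGHHS} W. Craig, P. Guyenne, J. Hammack, D. Henderson and C. Sulem, Solitary water wave interactions, \emph{Phys. Fluids} 18 (2006).
\bibitem{CW} W. Craig and C. E. Wayne, Mathematical aspects of surface water waves, \emph{Russian Math. Surveys} 62 (2007).
\bibitem{Du} V. Duch\^ene, Decoupled and unidirectional asymptotic models for the propagation of internal waves, arXiv:1208.6394.
\bibitem{FH} K. O. Friedrichs and D. H. Hyers, The existence of solitary waves, \emph{Comm. Pure Appl. Math.} 7 (1954).
\bibitem{HIT} B. Harrop-Griffiths, M. Ifrim and D. Tataru, Finite depth gravity water waves in holomorphic coordinates, \emph{Ann. PDE} 3 (2017); arXiv:1607.02409.
\bibitem{HW} A. Hoffman and C. E. Wayne, Counter-propagating two-soliton solutions in the Fermi-Pasta-Ulam lattice, \emph{Nonlinearity} 21 (2008).
\bibitem{La03} D. Lannes, Secular growth estimates for hyperbolic systems, \emph{J. Differential Equations} 190 (2003).
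\bibitem{La13} D. Lannes, \emph{The Water Waves Problem}, Math. Surveys Monogr. 188, AMS, 2013.
\bibitem{Ma} Y. Martel, Asymptotic $N$-soliton-like solutions of the subcritical and critical generalized Korteweg-de Vries equations, \emph{Amer. J. Math.} 127 (2005).
\bibitem{MM01} Y. Martel and F. Merle, Asymptotic stability of solitons for subcritical generalized KdV equations, \emph{Arch. Ration. Mech. Anal.} 157 (2001).
\bibitem{MM11} Y. Martel and F. Merle, Description of two soliton collision for the quartic gKdV equation, \emph{Ann. of Math.} 174 (2011).
\bibitem{MMM} Y. Martel, F. Merle and T. Mizumachi, Description of the inelastic collision of two solitary waves for the BBM equation, \emph{Arch. Ration. Mech. Anal.} 196 (2010).
\bibitem{MZ} C. Mascia and K. Zumbrun, Stability of large-amplitude viscous shock profiles of hyperbolic-parabolic systems, \emph{Arch. Ration. Mech. Anal.} 172 (2004).
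\bibitem{MRT} M. Ming, F. Rousset and N. Tzvetkov, Multi-solitons and related solutions for the water-waves system, \emph{SIAM J. Math. Anal.} 47 (2015).
\bibitem{Mi} T. Mizumachi, Asymptotic stability of lattice solitons in the energy space, \emph{Comm. Math. Phys.} 288 (2009).
\bibitem{PS} R. L. Pego and S.-M. Sun, Asymptotic linear stability of solitary water waves, \emph{Arch. Ration. Mech. Anal.} 222 (2016).
\bibitem{PW} R. L. Pego and M. I. Weinstein, Asymptotic stability of solitary waves, \emph{Comm. Math. Phys.} 164 (1994).
\bibitem{SW} G. Schneider and C. E. Wayne, The long-wave limit for the water wave problem I, \emph{Comm. Pure Appl. Math.} 53 (2000).
\bibitem{SM} C. H. Su and R. M. Mirie, On head-on collisions between two solitary waves, \emph{J. Fluid Mech.} 98 (1980).
\bibitem{Wr} J. D. Wright, Corrections to the KdV approximation for water waves, \emph{SIAM J. Math. Anal.} 37 (2005).
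\end{thebibliography}

\end{document}
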